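\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\SU{\mathcal{SU}_C}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cO{\mathcal O}
\newcommand\cU{\mathcal U}
\newcommand\PP{\mathbb P}
\newcommand\Fp{\overline{\mathbb F}_p}
\newcommand\sF{\mathsf F}
\newcommand\sV{\mathsf V}
\newcommand\sM{\mathsf M}
\newcommand\fA{\mathfrak A}
\newcommand\fB{\mathfrak B}
\DeclareMathOperator\sdim{sdim}
\DeclareMathOperator\pic{Pic}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Nrd{Nrd}
\DeclareMathOperator\Trd{Trd}
\DeclareMathOperator\trdeg{trdeg}

\begin{document}

\title[The stable dimension of $\SU(r)$]{Prime power ranks and the stable birational dimension of $\SU(r)$}
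\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a very general complex curve whose genus is large with respect to $r$. We prove that the moduli space $\SU(r)$ of semi-stable vector bundles of rank $r$ and trivial determinant is stably birational to a variety of smaller dimension if and only if $r$ is not a prime power. If $r$ has several prime factors, coherent systems give a smaller model for every curve of genus at least $3$, fibered in products of GIT quotients of point sets. If $r$ is a power of $p$, we degenerate the moduli space in characteristic $p$, removing one factor $p$ from the rank at a time, until we reach a variety which is not separably uniruled. In particular the reduction theorem of King and Schofield is optimal when the greatest common divisor of rank and degree is a prime power.
\end{abstract}

\maketitle

\section{Introduction}

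Let $C$ be a smooth projective complex curve of genus $g\geq 2$.

We write $\SU(r,L)$ for the moduli space of semi-stable vector bundles on $C$ of rank $r$ and determinant $L$, and $\SU(r)$ when $L$ is trivial. It is a unirational variety of dimension $(r^2-1)(g-1)$. The study of its birational type goes back to Narasimhan and Ramanan \cite{NR}, who identified $\SU(2)$ with $\PP^3$ in genus two. The main general result is due to King and Schofield \cite{KS}: if $h=\gcd(r,\deg L)$, there is a birational map
\begin{equation}\label{ks}
\SU(r,L)\dashrightarrow \SU(h)\times\PP^{(r^2-h^2)(g-1)}.
\end{equation}
This proves rationality for $h=1$, and leaves the question of how much further $\SU(h)$ can be simplified. The most classical obstruction says nothing, because a desingularization of $\SU(h)$ has trivial Brauer group \cite{BHH}. With the rationality problem in view, Bolognesi and Brivio \cite{BB} used coherent systems to present $\SU(r)$, birationally, as a family of GIT quotients $(\PP^{r-1})^{rg}//PGL(r)$ over $\PP^{(r-1)g}$.

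Let us define the \textit{stable dimension} $\sdim X$ of a variety $X$ as the least dimension of a variety stably birational to $X$. It is zero exactly when $X$ is stably rational. At the other extreme, $\sdim X=\dim X$ says that no parameter can be split off from $X$, even after adding any number of new variables. We decide for which ranks this happens, when the curve is very general of large genus.

\begin{theorem}\label{main}
Let $r\geq2$ and let $C$ be a very general curve whose genus is sufficiently large with respect to $r$. Then $\SU(r)$ is stably birational to a variety of smaller dimension if and only if $r$ is not a prime power.
\end{theorem}

The two implications have more precise forms. The first holds for all curves, and refines the fibration of \cite{BB}.

\begin{theorem}\label{composite}
Let $C$ be any curve of genus $g\geq2$ and let $r=q_1\cdots q_s$, with pairwise coprime factors $q_i\geq2$. Then $\SU(r)$ is stably birational to a fibration over $\PP^{(r-1)g}$ with general fiber
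$$\prod_{i=1}^s\ (\PP^{q_i-1})^{rg}//PGL(q_i).$$
If $s\geq2$ and $(r,g)\neq(6,2)$, this fibration has smaller dimension than $\SU(r)$.
\end{theorem}

For instance $\SU(6)$, of dimension $35g-35$, is stably birational to a variety of dimension $23g-11$. The second implication occupies most of the paper.

\begin{theorem}\label{primepower}
Let $q=p^\ell$ be a prime power and let $C$ be a very general curve of genus $g\geq 200p^{10}+2\ell$. Then
$$\sdim\SU(q)=\dim\SU(q)=(q^2-1)(g-1).$$
In particular $\SU(q)$ is not ruled.
\end{theorem}

For a fixed prime the bound grows only with the logarithm of the rank. For arbitrary determinant we obtain the following.

\begin{corollary}\label{optimal}
Suppose that $h=\gcd(r,\deg L)>1$, and let $q=p^\ell$ be the exact power of a prime $p\mid h$ which divides $h$. Let $C$ be very general of genus $g\geq200p^{10}+2\ell$.
\begin{enumerate}
\item We have $\sdim\SU(r,L)\geq(q^2-1)(g-1)$.
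\item If $h=q$, then $\SU(r,L)$ is birational to a product $Y\times\PP^N$ if and only if $N\leq(r^2-h^2)(g-1)$.
\end{enumerate}
\end{corollary}

The idea behind Theorem \ref{primepower} is the following. In characteristic $p$ the Weyl algebra is an algebra of degree $p$ which degenerates to a purely inseparable field extension of degree $p^2$. Accordingly, for suitable families of curves, the moduli space of rank $pm$ specializes to an inseparable Weil restriction of the moduli space of rank $m$ (Theorem \ref{degeneration}). The base of this Weil restriction is cut out by the condition that the determinant be trivial, and its equations can be read off from the formal group of the Jacobian. We choose the curves so that this base is not separably uniruled, and we repeat the construction $\ell$ times.

Several ingredients have precedents. Degeneration to varieties which are not separably uniruled is Koll\'ar's method \cite{Ko1}. Theorem \ref{composite} uses the argument of Katsylo \cite{Ka} and Schofield \cite{Sc} for matrix invariants of composite size, together with one in the spirit of \cite{Ko3}. The dichotomy itself resembles the one known for the canonical dimension of Severi--Brauer varieties, see \cite{CKM}. That one, however, comes from the absence of rational points, whereas our varieties are complex.

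We have not tried to optimize the constant $200p^{10}$. Our method does not reach small genus, and we do not determine the exact value of $\sdim\SU(r)$ when $r$ is not a prime power.

\medskip

\textbf{Description of contents.}

Section 2 contains the proof of Theorem \ref{composite}. In Section 3 we introduce a property which forces $\sdim X=\dim X$ and behaves well under specialization. Section 4 provides coordinates on moduli spaces which make sense for modules over an order. In Section 5 we construct our curves and describe their formal groups, and in Section 6 we study the resulting equations. The degeneration is carried out in Section 7. In Section 8 we return to complex curves and prove the remaining statements.

\section{Coherent systems and composite ranks}\label{coherent}

Let $L=\cO_C(B_1+\dots+B_r)$, where the $B_i$ are general effective divisors of degree $g$. Then $|L|\simeq\PP^{(r-1)g}$, and $\SU(q,L)\simeq\SU(q)$ for every divisor $q$ of $r$. Let $S_q$ be the variety of pairs $(B,v)$, where $B\in|L|$ is reduced and $v\colon B\to\PP^{q-1}$ is a map. It is irreducible and $PGL(q)$ acts generically freely on it. For $q=r$ the next lemma is contained in \cite{BB}.

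\begin{lemma}\label{grass}
The quotient $S_q/PGL(q)$ is birational to the product of $\SU(q)$ with a projective space.
\end{lemma}

\begin{proof}
The sequence
$$0\to F^*\to\cO_C^{\oplus q}\stackrel{v}{\longrightarrow}\cO_B\to0$$
identifies $S_q$ with the moduli space of maps $\cO_C^{\oplus q}\to F$ with $\det F\simeq L$ and reduced degeneracy divisor. By grouping the $B_i$ we find such a map where $F$ is a sum of non-special line bundles. Near this point the maps form a vector bundle over the irreducible stack of bundles with determinant $L$. Hence $S_q/PGL(q)$ is birational to the space of coherent systems $(F,V)$, with $F\in\SU(q,L)$ general and $V\subset H^0(F)$ of dimension $q$.

Here $h^0(F)=qj$ for some $j\geq1$. Fix $x\in C$. Over the function field of $\SU(q,L)$ the algebra $\End(F_x)$ descends to a central simple algebra $A$, and $\Hom(F_x,H^0(F))$ to a free $A$-module of rank $j$. The subspaces $V$ correspond to its submodules of rank one. These form a variety containing the affine space $A^{j-1}$ as a dense open set.
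\end{proof}

\begin{proof}[Proof of Theorem \ref{composite}]
Put $G=PGL(r)$, embed $H=\prod PGL(q_i)$ in $G$ by the tensor product, and let $T=S_{q_1}\times_{|L|}\dots\times_{|L|}S_{q_s}$. The fibration in the statement is $T/H\to|L|$. By Lemma \ref{grass} it is enough to show that the maps
$$S_r/G\longleftarrow S_r/H\longleftarrow (S_r\times_{|L|}T)/H\longrightarrow T/H$$
have stably rational generic fibers.

The generic $G$-torsor over $S_r/G$ defines an algebra $A$ of degree $r$. By primary decomposition $A=\bigotimes A_i$ with $\deg A_i=q_i$. So the generic fiber of the first map is $GL_1(A)/\widetilde H$, where $\widetilde H$ is the preimage of $\prod PGL_1(A_i)$. The factors $A_i$ are unique up to isomorphism over every extension of the ground field. Together with Hilbert's Theorem 90, this shows that all $\widetilde H$-torsors over fields are trivial. Thus the rational variety $GL_1(A)$ is birational to $\widetilde H\times(GL_1(A)/\widetilde H)$. Moreover $\widetilde H$ is stably rational, since $\prod GL_1(A_i)\to\widetilde H$ is a torsor under a split torus. This settles the first map.

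Over the generic point of $S_r/H$, or of $T/H$, we have algebras $A_i$ and a finite \'etale scheme $B$. The generic fibers of the other two maps are the Weil restrictions from $B$ of the product of the Severi--Brauer varieties of the $A_i$, and of the Severi--Brauer variety of $\bigotimes A_i$, respectively. In the first case the map $v$ splits $\bigotimes A_i$ over $B$, hence it splits every $A_i$ by coprimality. In the second case every $A_i$ is split over $B$, hence so is their product. Both generic fibers are therefore rational.

Finally, replacing two factors $a,b$ of $r$ by the single factor $ab$ increases $\dim T/H$ by
$$(a-1)(b-1)\bigl(rg-(a+1)(b+1)\bigr).$$
We have $(a+1)(b+1)\leq2ab$, with equality only for $ab=6$. So this number is positive unless $(r,g)=(6,2)$.
\end{proof}

\section{$R$-equivalence and specialization}

Let $X$ be a projective variety over an algebraically closed field $k$, let $K=k(X)$ and let $\eta\in X(K)$ be the tautological point. We call a point of $X(K)$ \textit{generic} if it lies over the generic point of $X$. Recall that two points of $X(K)$ are $R$-equivalent if they are joined by a chain of morphisms $\PP^1_K\to X$ meeting at $K$-points.

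\begin{definition}
We say that $X$ is \textit{$R$-rigid} if every point of $X(K)$ which is $R$-equivalent to $\eta$ is generic.
\end{definition}

A rational curve through a generic point can be transported to any other projective model. So this is a birational notion, and we use it for non-projective varieties as well. We use the condition that $X$ is \textit{not separably uniruled} in the following form: if $\kappa$ is finitely generated over $k$ and $k(X)\subset\kappa(t)$ is a separable extension, then $k(X)\subset\kappa$.

\begin{lemma}\label{rigid}
\begin{enumerate}
\item If $X$ is not separably uniruled, then it is $R$-rigid.
\item Let $X$ be $R$-rigid and let $f\colon Y\times\mathbb A^N\dashrightarrow X$ have a rational section which meets the domain of $f$. Then $\dim Y\geq\dim X$. In particular $\sdim X=\dim X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A morphism $\PP^1_K\to X$ through $\eta$ gives a rational map $X\times\PP^1\dashrightarrow X$ with a section. This map is separable, hence constant along $\PP^1$.

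(2) The section is a point $(y,v)\in Y(K)\times K^N$ with $f(y,v)=\eta$. Since $k$ is infinite, $f$ is defined at $(y,v_0)$ for some $v_0\in k^N$. The line from $v$ to $v_0$ shows that $f(y,v_0)$ is $R$-equivalent to $\eta$. So it is generic, and $Y\times\{v_0\}$ dominates $X$. The last assertion follows by applying this to the projection of $X\times\PP^a$ onto $X$.
\end{proof}

Let $O$ be a complete discrete valuation ring with algebraically closed residue field. If a smooth affine $O$-scheme has integral geometric fibers, the generic one birational to $Y$ and the special one to $Y_0$, we say that $Y$ \textit{specializes} to $Y_0$.

\begin{lemma}\label{special}
If $Y$ specializes to an $R$-rigid variety $Y_0$, then $Y$ is $R$-rigid.
\end{lemma}

\begin{proof}
Let $\mathcal Y$ be a projective closure of the smooth model. After a finite extension of $O$, a given chain from $\eta$ to a point $y$ is defined over the function field $K$ of $\mathcal Y$. The local ring of $\mathcal Y$ at the generic point of $Y_0$ is a discrete valuation ring, with fraction field $K$ and residue field $\kappa$, the function field of $Y_0$. For a projective scheme over a discrete valuation ring the specialization map $\mathcal Y(K)\to\mathcal Y(\kappa)$ respects $R$-equivalence (Koll\'ar, Madore; see \cite{Ko2} and \cite[\S6]{CT}). We get a chain in the special fiber starting at the tautological point of $Y_0$. By induction its curves lie on the closure of $Y_0$ and their end points are generic. So $y$ specializes to the generic point of $Y_0$, and therefore $y$ is generic.
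\end{proof}

Now let $X'\to X$ be a finite purely inseparable cover of smooth affine varieties over $\Fp$. For a smooth affine variety $Y$ over a field containing $\Fp$, we denote by
$$X\star Y\longrightarrow X$$
the Weil restriction of $X'\times Y$ along $X'\to X$. The cover is understood, and so is the extension of constants. A geometric fiber is the scheme of maps from a local Artinian scheme to $Y$, which is a tower of affine bundles over $Y$. Hence $X\star Y$ is smooth and integral, its birational type depends only on that of $Y$, and the universal map $(X\star Y)\times_XX'\to Y$ is smooth. For the same reason $X\star(-)$ preserves smooth morphisms with geometrically integral fibers.

\begin{lemma}\label{star}
\begin{enumerate}
\item If $Y$ specializes to $Y_0$ in equal characteristic $p$, then $X\star Y$ specializes to $X\star Y_0$.
\item If neither $X$ nor $Y$ is separably uniruled, then $X\star Y$ is not.
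\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply the Weil restriction to the smooth model. For (2), let $k(X\star Y)\subset\kappa(t)$ be separable. Then $k(X)\subset\kappa$, and $\kappa'=\kappa\otimes_{k(X)}k(X')$ is a field. The universal map gives a separable extension $k(Y)\subset\kappa'(t)$. So the corresponding point of $Y$ is defined over $\kappa'$, which means that our point of $X\star Y$ is defined over $\kappa$.
\end{proof}

\section{Matrix coordinates for vector bundles}

The coordinates of this section are values of a non-abelian Cauchy kernel, compare \cite{BZB}. Let $O$ be as above and let $\cC$ be a stable curve of compact type and genus $g\geq2$ over $O$. Fix a bound $r_0$ for the ranks. We make the following choices of pairwise disjoint sections in the smooth locus:
\begin{itemize}
\item a section $x_0$ and a sum $D$ of $g$ sections, such that $\cO(D-x_0)$ has no cohomology;
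\item sections $x_1,\dots,x_d$ such that $\Lambda=\cO(D+x_1+\dots+x_d)$ is globally generated;
\item sections $y_l$, more than $2r_0g+d$ on each component of the special fiber.
\end{itemize}
For the first choice it suffices that $D$ impose independent conditions on the sections of the dualizing sheaf of the special fiber. We trivialize $\Lambda$ along the $x_j$ and the $y_l$.

Let $E$ be a family of vector bundles over some $O$-algebra, such that $E(D-x_0)$ has no cohomology. Then evaluation gives isomorphisms
$$H^0(E(D))\simeq E_{x_0},\qquad H^0(E\otimes\Lambda)\simeq\bigoplus_{j=0}^dE_{x_j}.$$
The first one defines a map $s\colon E_{x_0}\otimes\cO\to E(D)$. Let $\cU_r$ be the stack of such bundles of rank $r$, of degree zero on every component, for which $E\otimes\Lambda$ is globally generated and $s$ is invertible along all $x_j$ and $y_l$. These conditions are open and hold for the trivial bundle. On $\cU_r$ the map $s$ identifies all these fibers with $E_{x_0}$, so the second isomorphism gives a surjection $\sigma\colon E_{x_0}^{\oplus d+1}\otimes\cO\to E\otimes\Lambda$. The values of $s^{-1}\sigma$ at the $y_l$ form a tuple
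$$Z(E)\in\End(E_{x_0})^N.$$
The construction is functorial in $E$, and commutes with base change and with finite flat restriction of scalars. In particular $Z(E)$ commutes with every endomorphism of $E$.

\begin{lemma}\label{mono}
Let $E,E'$ be families in $\cU_r$ over the same base, with $r\leq r_0$. An isomorphism $E_{x_0}\simeq E'_{x_0}$ which carries $Z(E)$ to $Z(E')$ extends uniquely to an isomorphism $E\simeq E'$.
\end{lemma}

\begin{proof}
The entries of $\det(s')\operatorname{adj}(s)\sigma-\det(s)\operatorname{adj}(s')\sigma'$ are sections of a line bundle of degree at most $2rg+d$ on each component. They vanish along all $y_l$, so they are zero. Since $\det s$ and $\det s'$ are not zero divisors, $\sigma$ and $\sigma'$ have the same kernel. This gives the isomorphism. It is unique because it must commute with $\sigma$ and $\sigma'$.
\end{proof}

Let $Q(\cC,r)$ parametrize the bundles in $\cU_r$ with trivial determinant and a basis of $E_{x_0}$, such that $Z(E)$ generates the matrix algebra. Put
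$$M(\cC,r)=Q(\cC,r)/PGL(r).$$
The action is free. By Lemma \ref{mono} the quotient has a monomorphism to the scheme of Azumaya algebras of degree $r$ with $N$ generators \cite{Pr}, so it is a scheme. The latter scheme has as local coordinates the coefficients of the generators and the structure constants in a basis of words. Consequently:
\begin{equation}\label{form}
\parbox{0.85\textwidth}{if a point of $M(\cC,r)$ with values in a field $K_1$ corresponds to an algebra $A$ with generators $Z$, and $K\subset K_1$ is its residue field, then $K\langle Z\rangle\otimes_KK_1=A$.}
\end{equation}

\begin{lemma}\label{moduli}
The scheme $M(\cC,r)$ is smooth over $O$, with geometrically integral fibers of dimension $(r^2-1)(g-1)$.
\end{lemma}

\begin{proof}
Bundles on a curve are unobstructed, and the determinant map is smooth because the trace $\mathcal End(E)\to\cO$ is surjective. The stack of $SL(r)$-bundles on a nodal curve is connected: it maps onto the corresponding stack for the normalization, with a power of $SL(r)$ as fiber. It remains to see that the special fiber is not empty.

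Take independent classes $\xi_1,\xi_2\in H^1(\cO)$ and traceless matrices $T_1,T_2$ which generate the matrix algebra. The first order deformation $\xi_1T_1+\xi_2T_2$ of the trivial bundle extends to a formal deformation with trivial determinant and parameter $t$. By Lemma \ref{mono} in rank one, the differential of $Z$ is injective on $H^1(\cO)$. So the entries of $(Z(t)-Z(0))/t$ span $T_1$ and $T_2$ modulo $t$. As $Z(0)$ is scalar, $Z(t)$ generates the matrix algebra at the generic point.
\end{proof}

We write $M(C,r)$ and $Q(C,r)$ for the fibers corresponding to a geometric fiber $C$ of $\cC$. For a smooth complex curve $M(C,r)$ is birational to $\SU(r)$.

\section{Curves of $p$-rank zero and their formal groups}

From now on $p$ is a prime, $n=p^2$, and $e$ is the least integer with $p^e\geq100p^6$.

We recall some Cartier theory in characteristic $p$, for which we refer to \cite{Zi}. The $p$-typical curves $\gamma(T)$ in a smooth commutative formal group form a module $\sM$ with operators $\sF$, $\sV$ and $[\lambda]$, where $(\sV^j[\lambda]\gamma)(T)=\gamma(\lambda T^{p^j})$ and $\sF\sV=\sV\sF=p$. A \textit{$\sV$-basis} is a lift $\gamma_1,\dots,\gamma_g$ of a basis of the tangent space $\sM/\sV\sM$. Every element of $\sM$ is then uniquely a sum $\sum\sV^j[\lambda_{ji}]\gamma_i$, and $(u_i)\mapsto\sum\gamma_i(u_i)$ is a coordinate system on the group. For each $\gamma\in\sM$ the map
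\begin{equation}\label{witt}
(u_0,u_1,\dots)\longmapsto\sum_j(\sF^j\gamma)(u_j)
\end{equation}
is a homomorphism from the formal group of Witt vectors. For the formal Jacobian of a curve, $\sF$ acts on $\sM/\sV\sM=H^1(\cO)$ as the Frobenius. If the curve is of compact type and $p$-rank zero over an algebraically closed field, $\sM$ is the Dieudonn\'e module of the Jacobian.

\begin{lemma}\label{kraft}
Let $C$ be a curve of compact type and $p$-rank zero over an algebraically closed field. There are a $\sV$-basis, a permutation $\pi$ and integers $e_i\geq0$, not all zero on any cycle of $\pi$, such that
$$\sF\gamma_i\equiv\sV^{e_i}\gamma_{\pi(i)}\pmod{\sV^{e_i+1}\sM}.$$
The curve $\Gamma\colon y^p-y=x^{2p^e+1}$ has genus $(p-1)p^e$ and $p$-rank zero, and for this curve some $e_i$ is at least $e$.
\end{lemma}

\begin{proof}
By Kraft's classification (see \cite[\S2]{Mo}), $\sM/p\sM$ has a basis arranged in cycles such that, for consecutive elements $x,x'$, either $\sF x=x'$ and $\sV x'=0$, or $\sF x=0$ and $\sV x'=x$. Both cases occur in each cycle, since $\sF$ and $\sV$ are nilpotent. Lifts of the elements with $\sF x\neq0$ form a $\sV$-basis with $\sF\gamma_i=\sV^{e_i}\gamma_{\pi(i)}+pm_i$. Now replace $\gamma_i$ by $\gamma_i-\sV m_i$.

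The genus and the $p$-rank of $\Gamma$ are given by the formulas of Hurwitz and Deuring--Shafarevich. At the point at infinity $dx$ vanishes to order $2(p-1)p^e-2$ and $x$ has a pole of order $p$. So $x^{p^e-1}dx$ is regular, and the $e$-th power of the Cartier operator sends it to $dx$. By Serre duality $\sF^e\neq0$ on $\sM/p\sM$. By the principal polarization $\sV^e\neq0$ on $\sM/p\sM$ too, so some $e_i\geq e$.
\end{proof}

\begin{lemma}\label{genustwo}
There is a stable curve $\cD$ of genus two over $\Fp[[\epsilon]]$, of compact type and $p$-rank zero, whose formal Jacobian has a $\sV$-basis with
$$\sF\gamma_1\equiv\sV[b_1]\gamma_1,\qquad \sF\gamma_2\equiv[b_0]\gamma_1+\sV[b_2]\gamma_1+\sV[b_3]\gamma_2\pmod{\sV^2\sM}.$$
Here $b_1,b_3$ are units and $b_0$ is a non-zero element of the maximal ideal.
\end{lemma}

\begin{proof}
The locus of $p$-rank zero in $\overline{\mathcal M}_2$ is pure of dimension one \cite[Thm.~2.3]{FG}. It consists of curves of compact type, and only finitely many of them are superspecial. So it contains a family whose special fiber is a union of two supersingular elliptic curves, and whose generic fiber has non-zero nilpotent Frobenius on $H^1(\cO)$. Choose the $\sV$-basis so that the tangent vector of $\gamma_1$ spans the image of this Frobenius. We obtain the stated equations, with $b_0$ as claimed, except for a further term $\sV[b]\gamma_2$ in $\sF\gamma_1$.

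Consider $\overline\sM=\sM/\sF\sM$ over the geometric generic point. It has length two. The second equation gives $\gamma_1\in\sV\overline\sM$. If $b\neq0$, the first gives $\sV\gamma_2\in\sV^2\overline\sM$. Then $\sV\overline\sM=0$ and $\overline\sM$ has length at most one, a contradiction. So $b=0$. Finally $\sF\sM=\sV\sM$ on the special fiber, which shows that $b_1b_3$ is a unit.
\end{proof}

\begin{definition}
A system $\Phi=(\Phi_1,\dots,\Phi_g)$ of polynomials in $\Fp[N_1,\dots,N_g]$ is \textit{admissible} if
$$\Phi_1=\beta_0N_2+\beta_1N_1^p+\beta_2N_2^p,\qquad\Phi_2=\beta_3N_2^p,\qquad\Phi_{\pi(i)}=N_i^{p^{e_i}}\quad(i\geq3),$$
where $\beta_0\beta_1\beta_3\neq0$, $\pi$ is a permutation of $\{3,\dots,g\}$, the $e_i\geq0$ are not all zero on any cycle of $\pi$, and at least $2n-1$ of them are $\geq e$. Its \textit{weights} are the rational numbers defined by
\begin{equation}\label{weights}
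w_1=w_2=\frac1{p+1},\qquad p^{e_i+1}w_i=p-1+w_{\pi(i)}\quad(i\geq3).
\end{equation}
\end{definition}

Going around the cycles of $\pi$ one sees that \eqref{weights} has a unique solution, and that $0<w_i<1$.

Let $k_0$ be algebraically closed of characteristic $p$. We call a stable curve $\cC$ over $k_0[[\epsilon]]$ \textit{admissible} if it is of compact type and is obtained by gluing $\cD$ to constant curves of $p$-rank zero, among which there are $2n-1$ copies of $\Gamma$.

\begin{proposition}\label{formal}
Let $\cC$ be admissible. There are a root $\varpi$ of $\epsilon$, a positive power $\hbar$ of $\varpi$, an admissible system $\Phi$ and a $\sV$-basis of the formal Jacobian with the following properties. All $\hbar^{w_i}$ are powers of $\varpi$, and the $i$-th coordinate of $\sum_j(\sF\gamma_j)(\hbar^{pw_j}N_j)$ is congruent to $\hbar^{p-1+w_i}\Phi_i(N)$ modulo $\varpi\hbar^{p-1+w_i}$.
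\end{proposition}

\begin{proof}
The Jacobian is the product of the Jacobians of the pieces, and we take the union of the bases of Lemmas \ref{genustwo} and \ref{kraft}. Choose $\varpi$ and $\hbar$ so that $b_0$ is a unit times $\hbar^{p(p-1)/(p+1)}$ and all $\hbar^{w_i}$ are powers of $\varpi$. Let $\beta_0$ be the residue of this unit and $\beta_1,\beta_2,\beta_3$ those of $b_1,b_2,b_3$. By \eqref{weights}, the terms displayed in the two lemmas contribute $\hbar^{p-1+w_i}\Phi_i(N)$ to the argument of $\gamma_i$, up to the allowed error. The other terms are divisible by $\hbar^{p(p-1)}$. All arguments are divisible by $\hbar^{p-1}$, so the group law agrees with ordinary addition modulo $\hbar^{2p-2}$. Both errors are divisible by $\hbar^p$, and $p>p-1+w_i$.
\end{proof}

\section{A variety which is not separably uniruled}

Fix an admissible system $\Phi$. Choose disjoint sets $I,J\subset\{3,\dots,g\}$ with $|I|=n$, $|J|=n-1$ and $e_i\geq e$ on $I\cup J$, and two distinct indices $i_1,i_2\in I$.

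\begin{definition}\label{structure}
A \textit{$\Phi$-structure} over a field $F\supset\Fp$ consists of a field extension $F'/F$ of degree $n$ with $F'^p\subset F$, an $F$-linear form $\tau\colon F'\to F$ with $\tau(1)=0$, and non-zero elements $z_1,\dots,z_g\in F'$. Putting $N_i=z_i^p$, we require:
\begin{enumerate}
\item $\tau(z_i)=\Phi_i(N)$ for all $i$;
\item $(z_i)_{i\in I}$ is a basis of $F'$, and $F'=F(z_{i_1},z_{i_2})$;
\item if $z_j=\sum_{i\in I}c_{ji}z_i$, there are derivations $\partial_0,\partial_1,\partial_2$ of $F$ such that the matrix $(Dc_{ji})_{j\in J,\,i\in I}$ has rank $n-1$, where
$$Df=\det\bigl(\partial_sf,\ \partial_sN_{i_1},\ \partial_sN_{i_2}\bigr)_{s=0,1,2}.$$
\end{enumerate}
\end{definition}

The key point is that such a structure cannot move along a line. As in the $abc$ theorem for function fields, we bound heights by differentiating a linear relation.

\begin{proposition}\label{height}
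Let $\kappa$ be finitely generated over an algebraically closed field. For any $\Phi$-structure over $F=\kappa(t)$, all $N_i$ belong to $\kappa$.
\end{proposition}

\begin{proof}
Let $P$ be a closed point of $\PP^1_\kappa$, with local ring $\cO_P$. We denote by $o_P(f)$ the order of pole of $f$ at $P$, which is negative at a zero. It extends uniquely to $F'$, with values in $\frac1p\mathbb Z$. In all sums and counts $P$ is weighted by its degree. Let $\cO'_P$ be the integral closure of $\cO_P$ in $F'$, and let $\nu_P$ be the largest order of pole in $\tau(\cO_P')$. Normalization is finite and $\tau\neq0$, so $\nu_P=0$ for almost all $P$. With $\rho_P=\nu_P+1-\frac1p$ we have
\begin{equation}\label{local}
o_P(\tau(u))\leq\rho_P+o_P(u)\qquad(u\in F').
\end{equation}
Put
$$H^\pm=\sum_P\max(0,\pm\nu_P),\qquad h_P=\max\bigl(0,\max_{i\in I\cup J}o_P(N_i)\bigr),\qquad h=\sum_Ph_P.$$

\smallskip
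\textit{Step 1: local estimates.} We omit $P$ from the notation. For $i\geq3$, \eqref{local} gives $p^{e_i}o(N_i)\leq\rho+o(N_{\pi(i)})/p$. Comparing with \eqref{weights} around a cycle of $\pi$, we get
\begin{equation}\label{cycles}
o(N_i)\leq\omega_i\rho,\qquad\omega_i=\frac{p\,w_i}{p-1}<\frac p{p-1}.
\end{equation}
For $i\in I\cup J$ we have $\omega_i\leq2p^{-e}$, again by \eqref{weights}. The equation $\tau(z_2)=\beta_3N_2^p$ gives
\begin{equation}\label{plus}
o(N_2)\leq\theta_+\rho,\qquad\theta_+=\frac p{p^2-1}.
\end{equation}
Suppose $\nu\leq0$. Since $o(N_i)$ is an integer, these estimates show that $N_i$ has no pole for $i\geq2$. If $N_1$ had a pole, then $o(\Phi_1)=p\,o(N_1)$, and \eqref{local} would give $o(N_1)\leq\theta_+\rho<1$. Hence
\begin{equation}\label{nopole}
\text{no $N_i$ has a pole where $\nu\leq0$,}\qquad\text{and}\qquad h\leq4p^{-e}H^+.
\end{equation}

Suppose now $\nu<0$. The element $u=\Phi_1(N)^{1/p}$ differs from $\beta_0^{1/p}z_2$ by an element of $F$. Since $\tau(1)=0$, we have $\tau(u)=\beta_0^{1/p}\beta_3N_2^p$. On the other hand $p\,o(u)=o(\tau(z_1))\leq\rho$. By \eqref{local},
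\begin{equation}\label{minus}
o(N_2)\leq\theta_-\rho\quad\text{if }\nu<0,\qquad\theta_-=\frac{p+1}{p^2}.
\end{equation}
Note that $\theta_\pm<1$ and $\theta_--\theta_+\geq1/(3p^2)$.

\smallskip
\textit{Step 2: $H^+-H^-\leq4n^2h$.} Consider the coordinate functions $\lambda\colon F\to F^p$ for the basis formed by the elements $bt^j$, where $b$ runs through a basis of $\kappa/\kappa^p$ and $0\leq j<p$. They preserve every $\cO_P$, also at infinity. So $o_P(\lambda(N_i))\leq ph_P$ for $i\in I\cup J$. The $N_i$ with $i\in I$ are linearly independent over $F^p$. Hence there are $n$ coordinate functions $\lambda_k$ with $\det(\lambda_k(N_i))=\Delta^p\neq0$, and $o_P(\Delta)\leq nh_P$.

If $u=\sum_{i\in I}c_iz_i$, then $\lambda_k(u^p)=\sum c_i^p\lambda_k(N_i)$. Cramer's rule gives $o_P(\Delta c_{ji})\leq nh_P$ for $j\in J$. It also gives $o_P(\Delta c_i)\leq(n-1)h_P$ if $u\in\cO'_P$. As $\tau(u)=\sum c_i\Phi_i$, we deduce $\nu_P\leq(n-1)h_P+\max_{i\in I}o_P(\Phi_i/\Delta)$. Summing over $P$,
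\begin{equation}\label{sum}
H^+-H^-\leq(n-1)h+\sum_P\max_{i\in I}o_P(\Phi_i).
\end{equation}
The last sum depends only on the point $[\Phi_i]_{i\in I}$ of projective space.

Condition (3) is the non-vanishing of a polynomial in $\partial_0,\partial_1,\partial_2$. So we may take these in $\operatorname{Der}(\kappa)\oplus\kappa\,\partial/\partial t$, which is Zariski dense in $\operatorname{Der}(F)$. They then preserve every $\cO_P$ and at most double the order of a pole. The derivation $D$ kills $F'^p=F^p(N_{i_1},N_{i_2})$, which contains all $\Phi_i(N)$. Applying it to $\Phi_j=\sum c_{ji}\Phi_i$ we find
$$\sum_{i\in I}(\Delta^2Dc_{ji})\,\Phi_i=0\qquad(j\in J).$$
The coefficients of $D$ have poles of order at most $4h_P$. Hence the entries $\Delta D(\Delta c_{ji})-\Delta c_{ji}D\Delta$ of this system have poles of order at most $(3n+4)h_P$. The system has rank $n-1$, so $[\Phi_i]$ is given by its maximal minors. Thus the last sum in \eqref{sum} is at most $(n-1)(3n+4)h$. Since $(n-1)(3n+5)\leq4n^2$, the step is proved.

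\smallskip
\textit{Step 3: there are at most $(4n^2+4)h$ points with $\nu\neq0$.} Fix $i\in I$. By \eqref{cycles}, $N_i$ vanishes where $\nu<0$, so there are at most $h$ such points. The set $\Sigma$ of poles of $N_i$ also has at most $h$ points. Moreover
$$0=\sum_Po_P(N_i)\leq\omega_i\Bigl(\sum_{P\in\Sigma}(\nu_P+1)+\sum_{\nu_P<0}(\nu_P+1)\Bigr),$$
so $\sum_{P\in\Sigma}\nu_P\geq H^--2h$. Therefore at most $H^+-H^-+2h$ points outside $\Sigma$ have $\nu>0$. We conclude by Step 2.

\smallskip
\textit{Step 4: conclusion.} By \eqref{plus}, \eqref{nopole} and \eqref{minus},
$$0=\sum_Po_P(N_2)\leq\theta_+H^+-\theta_-H^-+\#\{P:\nu_P\neq0\}.$$
Using Steps 2 and 3, then \eqref{nopole} and the choice of $e$, we obtain
$$\frac{H^+}{3p^2}\leq(\theta_--\theta_+)H^+\leq(8p^4+4)h\leq33p^{4-e}H^+\leq\frac{33}{100}\cdot\frac{H^+}{p^2}.$$
So $H^+=0$. By \eqref{nopole} no $N_i$ has a pole.
\end{proof}

We now construct a $\Phi$-structure. Let $a,b$ be indeterminates, $F_0=\Fp(a,b)$ and $F_0'=F_0(x,y)$, where $x^p=a$ and $y^p=b$. Let $\tau\colon F'_0\to F_0$ be the coefficient of $x^{p-1}y^{p-1}$ in the monomial basis. The equations
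$$\tau(z_i)=\Phi_i(z_1^p,\dots,z_g^p)\qquad(1\leq i\leq g)$$
define a subscheme of the affine space $F_0'^{\,g}$ over $F_0$. The right hand sides have differential zero. So this subscheme is smooth, with tangent space $(\ker\tau)^g$ at each point. Let $F_U$ be the function field of one of its components. It has transcendence degree $2+(n-1)g$ over $\Fp$. Put $F_U'=F_U(x,y)$, and let $z_i\in F'_U$ be the tautological elements.

\begin{lemma}\label{generic}
These data form a $\Phi$-structure over $F_U$. Let $F_1\subset F_U$ be the field generated over $\Fp$ by the $N_i$ and by the coordinates of the elements $1$, $z_j$, $z_jz_k$ in the basis $(z_i)_{i\in I}$. Then the differentials of the elements of $F_1$ span a subspace of $\Omega_{F_U}$ of dimension at least $(n-1)(g-1)$.
\end{lemma}

\begin{proof}
We extend derivations of $F_U/F_0$ to $F_U'$ by letting them kill $x$ and $y$. Then $\partial\mapsto(\partial z_i)$ identifies them with $(\ker\tau)^g$. In particular all $z_i$ are non-zero.

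If a multilinear relation over $F_0$ holds among the $z_i$, then differentiation allows us to replace any of them by any monomial in $\ker\tau$. Thus the vanishing of $\det(z_i)_{i\in I}$ would imply $\tau(z_i)=0$ for $i\in I$. This is impossible, because $\Phi_i(N)$ is a power of some $N_j$. Likewise the Jacobian of $z_{i_1},z_{i_2}$ with respect to $x,y$ is non-zero, as we see by replacing them by $x,y$. This proves (2).

For (3), choose $\partial_0$ so that $\partial_0z_i=0$ for $i\in I$ and $(\partial_0z_j)_{j\in J}$ is a basis of $\ker\tau$. Then $\partial_0$ kills all $N_i$, and $(\partial_0c_{ji})$ has rank $n-1$. By (2), $N_{i_1}$ and $N_{i_2}$ are $p$-independent. So $\partial_1,\partial_2$ can be chosen with $D=\partial_0$.

Finally let $\partial$ be a derivation of $F_U$ which kills $F_1$. It kills $F_U^p(N_{i_1},N_{i_2})$, hence $a$ and $b$. It has two extensions to $F_U'$: the one above, and one which kills all $z_i$. Their difference $\theta$ is a derivation of $F'_U/F_U$ with $\theta z_i=\partial z_i\in\ker\tau$. So $\theta$ determines $\partial$, and $\tau\circ\theta=0$. Write $\theta=f\partial_x+f'\partial_y$. Integration by parts shows that $\tau\circ\theta=0$ means $\partial_xf+\partial_yf'=0$. The image of $(f,f')\mapsto\partial_xf+\partial_yf'$ is $\ker\tau$, so these $\theta$ form a space of dimension $n+1$. It remains to note that $2+(n-1)g-(n+1)=(n-1)(g-1)$.
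\end{proof}

\begin{corollary}\label{notuniruled}
Assume that $\trdeg F_1\leq(n-1)(g-1)$. Then $F_U/F_1$ is separable. If $X$ is a variety whose function field is a finite extension of $F_1$ inside $F_U$, then $X$ is not separably uniruled.
\end{corollary}

\begin{proof}
By Lemma \ref{generic} the map $\Omega_{F_1}\otimes F_U\to\Omega_{F_U}$ is injective, which is the first assertion. The $\Phi$-structure descends to $F_1$, with $F_1'=\bigoplus_{i\in I}F_1z_i$. Indeed, (3) is an open condition on derivations of $F_1$ which can be satisfied after extending scalars to $F_U$. The structure then extends to every separable extension of $F_1$, since derivations do.

Let $\Fp(X)\subset\kappa(t)$ be separable. By Proposition \ref{height} the $N_i$ lie in $\kappa$. The $p$-th powers of the other generators of $F_1$ are the coefficients of uniquely determined $\kappa(t)^p$-linear relations among elements of $\kappa$, so they lie in $\kappa^p$. Thus $F_1\subset\kappa$, and $\Fp(X)\subset\kappa$ because it is algebraic over $F_1$.
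\end{proof}

The assumption on $\trdeg F_1$ will be verified in the next section.

\section{The degeneration and its special fiber}

\begin{theorem}\label{degeneration}
Let $\cC$ be an admissible curve over $k_0[[\epsilon]]$, with geometric generic fiber $C$ and special fiber $C_0$, and let $m\geq1$. There is a variety $X$ over $\Fp$ which is not separably uniruled, with a purely inseparable cover of degree $p^2$, such that $M(C,pm)$ specializes to $X\star M(C_0,m)$.
\end{theorem}

\begin{proof}
We take $\varpi,\hbar,\Phi,\gamma_i$ from Proposition \ref{formal} and put $O=k_0[[\varpi]]$, $k=k_0((\varpi))$. Let $U'\to U$ be a model of $F'_U/F_U$, and let $\kappa_1$ be the function field of $U\star Q(C_0,m)$ over $k_0$. Over $F'=\kappa_1(x,y)$ we have the elements $z_i$, and a tautological bundle $\overline E$ on $C_0$ of rank $m$ with trivial determinant. Put $R=\kappa_1[[\varpi]]$ and $K_1=\kappa_1((\varpi))$. We will construct a $K_1$-point of $M(\cC,pm)$ and compute the valuation which it induces.

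\smallskip
\textit{Step 1: the Weyl order.} Let
$$\fB=R\langle\xi,\eta\rangle/(\xi\eta-\eta\xi-\hbar,\ \xi^p-a,\ \eta^p-b).$$
It is free of rank $n$ over $R$, and $\fB[1/\varpi]$ is central simple of degree $p$. The ring $\fB/\hbar$ is commutative and $\fB/\varpi=F'$. Every basis monomial $\xi^i\eta^j$ other than $\xi^{p-1}\eta^{p-1}$ is a scalar multiple of a commutator. The standard representation on truncated polynomials gives $\Trd(\xi^{p-1}\eta^{p-1})=-\hbar^{p-1}$. Hence $\Trd$ is divisible by $\hbar^{p-1}$ on $\fB$, and $-\Trd/\hbar^{p-1}$ reduces to $\tau$.

Let $s_j(u)$ be the $j$-th elementary symmetric function of the reduced eigenvalues of $u\in\fB$. By Newton's identities $s_1,\dots,s_{p-1}$ are divisible by $\hbar^{p-1}$. By Cayley--Hamilton $s_p(u)\equiv u^p\pmod\varpi$. These statements hold identically in the coordinates of $u$.

\smallskip
\textit{Step 2: a cocycle with trivial reduced norm.} Cover $C_0\otimes\kappa_1$ by two dense affine open sets on which $\overline E$ is trivial as an $SL(m)$-bundle. After shrinking one of them, the transition matrix is a product of elementary matrices. Let $S$ be the ring of functions of the formal completion of $\cC_R$ on their intersection. Represent $\gamma_i$ by a cocycle $\delta_i(T)\in1+TS[[T]]$. For $\tilde z_i\in\fB$ put
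$$u_i=\hbar^{w_i}\tilde z_i,\qquad\delta=\delta_1(u_1)\cdots\delta_g(u_g)\in(\fB\otimes S)^*.$$

\smallskip
\textit{Claim: the $z_i$ have lifts $\tilde z_i$ for which the cocycle $\Nrd\delta$ defines the trivial line bundle.}

\smallskip
If $T_1,\dots,T_p$ are the reduced eigenvalues of $u_i$, the class of $\Nrd\delta_i(u_i)$ in the formal Jacobian is $\sum_\sigma\gamma_i(T_\sigma)$. This is the image under \eqref{witt} of the Witt vector $\sum_\sigma[T_\sigma]$. The $j$-th component of that vector is a polynomial in $s_1,\dots,s_p$ of weight $p^j$, and for $j=0$ it is $s_1$. Let $\mathfrak a=(s_1,\dots,s_{p-1})$. Ghost components show that modulo $\mathfrak a$ the vector is $(0,(-1)^{p-1}s_p,0,\dots)$. For $j\geq1$ no monomial of weight $p^j$ has exactly one factor in $\mathfrak a$. So in characteristic $p$ the vector is $(s_1,s_p,0,\dots)$ modulo $\mathfrak a^2$. By Step 1, $\mathfrak a^2$ is divisible by $\hbar^p$. Therefore the class of $\Nrd\delta$ is
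$$\sum_i\gamma_i(\Trd u_i)+\sum_i(\sF\gamma_i)(\Nrd u_i)\pmod{\hbar^p}.$$
By Proposition \ref{formal} its $i$-th coordinate is $\hbar^{p-1+w_i}\Psi_i$, where $\Psi_i$ is a restricted power series over $R$ in the coordinates of the $\tilde z_j$, whose reduction modulo $\varpi$ is
$$-\tau(z_i)+\Phi_i(z_1^p,\dots,z_g^p).$$
These reductions vanish at our point and have independent differentials. The claim follows from Hensel's lemma.

\smallskip
\textit{Step 3: a bundle of rank $pm$.} Lift the transition matrix of $\overline E$ to a product of elementary matrices over $\fB\otimes S$, and multiply it by $\operatorname{diag}(\delta,1,\dots,1)$. By Grothendieck's existence theorem we obtain a locally free right $\fB\otimes\cO$-module $E$ of rank $m$ on $\cC_R$. Its reduced norm is trivial and $E/\varpi=\overline E$. Moreover $E/\hbar$ is a family of vector bundles over the commutative ring $\fB/\hbar$, with
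\begin{equation}\label{det}
\det(E/\hbar)=\sum_i\gamma_i(u_i).
\end{equation}

Over an algebraic closure of $K_1$, Morita equivalence writes $E$ as the sum of $p$ copies of a vector bundle $\mathcal E$ of rank $pm$. The determinant of $\mathcal E$ is the reduced norm of $E$, so it is trivial. Since $\overline E\in\cU_m$, openness gives $\mathcal E\in\cU_{pm}$. By functoriality its coordinates $Z$ lie in
$$\fA=\End_\fB(E_{x_0})\simeq M_m(\fB),$$
and they reduce to the coordinates of $E/\hbar$.

\smallskip
\textit{Step 4: the algebra $k\langle Z\rangle$ contains an $R$-basis of $\fA$.} Suppose $m=1$. By Lemma \ref{mono}, $Z$ is a monomorphism on a neighborhood of the origin in the Jacobian, so it is surjective on completed local rings. By \eqref{det}, $u_i$ is congruent modulo $\hbar$ to a polynomial in $Z$ over $O$. Divide by $\hbar^{w_i}$. As $w_i<1$, we get elements of $k\langle Z\rangle\cap\fA$ which reduce to the $z_i$, and those with $i\in I$ form a basis.

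Suppose $m>1$, and let $\mathfrak S\subset M_m(F')$ be the $\kappa_1$-algebra generated by $Z(\overline E)$. By the definition of $Q(C_0,m)$ we have $F'\mathfrak S=M_m(F')$. So $\mathfrak S$ is prime, hence simple, its center is a subfield $F''$ of $F'$, and $\mathfrak S\otimes_{F''}F'=M_m(F')$. It follows that the point $[\overline E]$ of $M(C_0,m)$ is defined over $F''$. Take a generically smooth rational map from $M(C_0,m)$ to $\mathbb A^2$. Since $[\overline E]$ is the generic point of a Weil restriction, its image is a pair of elements of $F'$ whose $2n$ coordinates are algebraically independent over $F_0$. Their Jacobian with respect to $x,y$ is non-zero, so they generate $F'$. Hence $F''=F'$, and words in $Z$ span $\fA/\varpi$.

\smallskip
\textit{Step 5: descent.} By Step 4, $\mathcal E$ defines a point of $M(\cC,pm)$. It is defined over $K_1$, because its algebra with generators is. Let $K\subset K_1$ be its residue field, let $O_K=K\cap R$ and $\kappa=O_K/\varpi$. By \eqref{form} and Step 4, the ring $\fA_K=\fA\cap K\langle Z\rangle$ satisfies $\fA_K\otimes_{O_K}R=\fA$. Let $\mathfrak Z$ be the center of $\fA_K/\hbar$. Since $R$ is faithfully flat over $O_K$, we have $\mathfrak Z\otimes_{O_K}R=\fB/\hbar$. In particular $\kappa'=\mathfrak Z/\varpi$ is a subfield of $F'$ with $\kappa'\otimes_\kappa\kappa_1=F'$.

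As $Z$ lies in $\fA_K$, the two pull-backs of $E/\hbar$ to $(\fB/\hbar)\otimes_{\mathfrak Z}(\fB/\hbar)$ have locally conjugate coordinates. By Lemma \ref{mono} they are isomorphic locally on the base. By faithfully flat descent, $[\overline E]$ is defined over $\kappa'$ and the point \eqref{det} is defined over $\mathfrak Z$. Thus the class of $u_i$ lies in $\mathfrak Z\cap\hbar^{w_i}(\fB/\hbar)=\hbar^{w_i}\mathfrak Z$, and so $z_i\in\kappa'$.

It follows that $\kappa$ contains $F_1$ and that $\kappa'=\kappa\otimes_{F_1}F_1'$. Let $X_1'\to X_1$ be a model of $F_1'/F_1$. The point $[\overline E]$ now shows that $\kappa$ contains the function field $\kappa_0$ of $X_1\star M(C_0,m)$.

\smallskip
\textit{Step 6: the residue field.} We have
$$\trdeg F_1+n(m^2-1)(g-1)\leq\trdeg_{k_0}\kappa\leq\trdeg_kK\leq(nm^2-1)(g-1).$$
So $\trdeg F_1\leq(n-1)(g-1)$, and Corollary \ref{notuniruled} applies. By Lemma \ref{generic} the opposite inequality holds too, so we have equality throughout. Hence $K$ is the function field of $M(\cC,pm)$, and $\kappa$ is finite over $\kappa_0$.

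Let $\widetilde F_1$ be the algebraic closure of $F_1$ in $F_U$. It is separable over $F_1$. The extensions $F_U/\widetilde F_1$ and $\kappa_0/F_1$ are regular, and $Q(C_0,m)\to M(C_0,m)$ is smooth with geometrically integral fibers. So $\kappa_1$ is a regular extension of the field $\widetilde F_1\otimes_{F_1}\kappa_0$, which therefore contains $\kappa$. By Galois theory $\kappa=\Fp(X)\otimes_{F_1}\kappa_0$ for some intermediate field $F_1\subset\Fp(X)\subset\widetilde F_1$. This is the function field of $X\star M(C_0,m)$, for the cover pulled back from $X_1$. By Corollary \ref{notuniruled}, $X$ is not separably uniruled.

Finally, lift a transcendence basis of $\kappa/k_0$ to elements $f_j\in O_K$. Then $O_K$ is a local ring of the normalization of $O[f_j]$ in $K$, which is of finite type over $O$. At this point the special fiber is reduced, because $\varpi$ is a uniformizer of $O_K$. Since $k_0$ is perfect, an affine neighborhood of the point is the smooth model we want.
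\end{proof}

\section{Application to complex curves}

\begin{theorem}\label{final}
Let $q=p^\ell$ and let $C$ be a very general complex curve of genus $g\geq200p^{10}+2\ell$. Then $\SU(q)$ is $R$-rigid.
\end{theorem}

\begin{proof}
Since $p^e<100p^7$, the total genus of $2n-1$ copies of $\Gamma$ is less than $200p^{10}$. So there is a chain $C_0$ of genus $g$ over $k_0=\Fp$ made of these copies, of $\ell$ copies of the special fiber of $\cD$, and of supersingular elliptic curves. For $j=1,\dots,\ell$ let $k_j$ be an algebraic closure of $k_{j-1}((\epsilon_j))$. Deform $C_{j-1}$ over $k_{j-1}[[\epsilon_j]]$ by letting its $j$-th piece of genus two vary in the family $\cD$ and keeping the other pieces constant. This is an admissible curve, and we call its geometric generic fiber $C_j$.

By Theorem \ref{degeneration}, $M(C_j,p^j)$ specializes to $X_j\star M(C_{j-1},p^{j-1})$, where $X_j$ is defined over $\Fp$ and is not separably uniruled. Put
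$$Y_j=X_\ell\star\bigl(X_{\ell-1}\star\cdots\star(X_{j+1}\star M(C_j,p^j))\bigr).$$
By Lemma \ref{star}(1), $Y_j$ specializes to $Y_{j-1}$. Since $M(C_0,1)$ is a point, Lemma \ref{star}(2) shows that $Y_0$ is not separably uniruled. By Lemmas \ref{rigid}(1) and \ref{special}, $Y_\ell=M(C_\ell,q)$ is $R$-rigid.

The versal deformation of $C_\ell$ over the Witt ring $W(k_\ell)$ is smooth of relative dimension $3g-3$. Avoiding countably many hypersurfaces in it, we find a lift of $C_\ell$ to $W(k_\ell)$ whose generic fiber maps to the generic point of $\mathcal M_g$ over $\mathbb Q$. By Lemmas \ref{moduli} and \ref{special}, the moduli space of rank $q$ on its geometric generic fiber is $R$-rigid. The ground field of this fiber is isomorphic to $\mathbb C$, as it is algebraically closed of characteristic zero and has the cardinality of the continuum. The complex curves with generic moduli over $\mathbb Q$ are all conjugate under automorphisms of $\mathbb C$, so the theorem holds for each of them.
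\end{proof}

Theorem \ref{primepower} follows from Theorem \ref{final} and Lemma \ref{rigid}(2). Together with Theorem \ref{composite} it gives Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{optimal}]
(1) By \eqref{ks} we may replace $\SU(r,L)$ by $\SU(h)$, and then by the variety $T/H$ of Section \ref{coherent}, formed with the prime power factors $q_1=q,q_2,\dots,q_s$ of $h$. Consider the maps
$$T/H\dashrightarrow S_q/PGL(q)\dashrightarrow\SU(q).$$
The generic fiber of the first is dominated by a product of Weil restrictions of projective spaces, and that of the second is rational by Lemma \ref{grass}. So rational points are dense in the generic fiber of the composition. If $(T/H)\times\PP^a$ is birational to $Y\times\mathbb A^N$, the resulting map $Y\times\mathbb A^N\dashrightarrow\SU(q)$ has therefore a rational section meeting its domain. By Theorem \ref{final} and Lemma \ref{rigid}(2), $\dim Y\geq(q^2-1)(g-1)$.

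(2) The condition is necessary by (1) and sufficient by \eqref{ks}.
\end{proof}

\end{document}
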